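\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ep}{\varepsilon}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spt}{\operatorname{spt}}

\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Cor}[The]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[The]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Failure of the density theorem in normed spaces]
{Preiss' density theorem fails in finite dimensional normed spaces}
\author{Claude}
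\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 28A75. Secondary 28A78, 46B20, 53C17.}
\keywords{density, rectifiability, uniform measure, normed space, homogeneous group}

\begin{abstract}
We give a negative answer to the density problem in finite dimensional normed spaces, which are the homogeneous groups of step one. We construct a strictly convex norm of class $C^1$ and a compact, Ahlfors regular, purely unrectifiable set whose Hausdorff measure has a positive and finite density almost everywhere. The density ratios also satisfy a Carleson estimate, so the quantitative forms of Preiss' theorem fail as well. The main tool is a uniform measure that is flat at infinity without being flat.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Densities connect a measure with the geometry of its support. Rectifiable subsets of any metric space have a density almost everywhere \cite{Kir}, and the area formulas of Magnani \cite{Mag} for submanifolds of homogeneous groups are proved by computing a density through a blow-up. The outcome of that computation, the spherical factor, records how area depends on the shape of the metric unit ball.

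The {\em density problem} asks for the converse. Suppose that a Radon measure $\mu$ satisfies
\begin{equation}\label{eq:density}
0<\lim_{r\to0^+}\frac{\mu(\B(x,r))}{r^k}<+\infty\qquad\text{for $\mu$-a.e.\ $x$}.
\end{equation}
Must $\mu$ be an area measure, carried by countably many $k$-dimensional surfaces? For Euclidean balls the answer is affirmative. This is the theorem of Preiss \cite{Pre}, which completed the work of Besicovitch \cite{Bes}, Marstrand \cite{Mar} and Mattila \cite{Mat75}. We refer to \cite{DeL} for an exposition and to \cite{Pig} for a recent approach. Preiss' proof depends on the scalar product in an essential way, and its extension to other distances is a long-standing problem, see for instance \cite{Lor03}, \cite{CT}, \cite{DM}.

In normed spaces, Lorent proved that locally 2-uniform measures in $\ell^3_\infty$ are rectifiable \cite{Lor03} and obtained a Marstrand type theorem for polytopes \cite{Lor07}. Del Nin and Merlo showed that \eqref{eq:density} forces $k$ to be an integer for every norm in the plane \cite{DM}. For the Kor\'anyi distance, the density theorem holds in the first Heisenberg group and in codimension one in all Heisenberg groups \cite{CT}, \cite{CMT}, \cite{Mer22}, \cite{Mer23}, \cite{AM}. Counterexamples are known in Hilbert space \cite{Pre}, among abstract metric spaces \cite{Bat} and in the parabolic plane with the box distance \cite[Theorem~1.2]{MMP}. The last one, due to Merlo, Mourgoglou and Puliatti, is the closest to our subject. It relies on the second layer of the group, where the distance is a snowflake. To our knowledge, no counterexample was known in a finite dimensional normed space.

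The purpose of this paper is to show that the density theorem already fails in such spaces, even when the unit sphere has no corners and contains no segments. We denote by $\cH^k_0$ and $\cS^k_0$ the Hausdorff and the spherical measure of the distance under consideration (Section~\ref{sect:notions}).

\begin{The}[Failure of the density theorem]\label{t:main}
There exist integers $k_0$ and $n_0$ with the following property. If $k\ge k_0$ and $n\ge k+n_0$ are integers, then there are a strictly convex norm on $\R^n$, of class $C^1$ away from the origin, and a compact set $E\subset\R^n$ such that
\begin{enumerate}
\item $E$ is Ahlfors $k$-regular, in particular $0<\cH^k_0(E)<+\infty$,
\item $E$ is purely $k$-unrectifiable,
\item for a constant $\theta\in(0,+\infty)$ and for $\cH_0^k$-a.e.\ $x\in E$ we have
\[
\lim_{r\to0^+}\frac{\cH^k_0(E\cap\B(x,r))}{r^k}=\theta .
\]
\end{enumerate}
Moreover, $\cS^k_0\res E$ is a constant multiple of $\cH^k_0\res E$.
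\end{The}

In Euclidean space there are quantitative forms of Preiss' theorem. An Ahlfors regular measure is uniformly rectifiable if it satisfies the weak constant density condition \cite{DS}, \cite{Tol}, or a Carleson estimate for the squared differences of its density ratios \cite{CGLT}. Our set satisfies an estimate stronger than both, hence neither criterion extends to general norms.

\begin{The}[Carleson estimate]\label{t:carleson}
The set $E$ of Theorem~\ref{t:main} can be chosen so that, for a constant $C$, all $x_0\in E$ and all $0<R\le1$,
\begin{equation}\label{eq:carleson}
\int_{E\cap\B(x_0,R)}\int_0^R\bigg|\frac{\cH^k_0(E\cap\B(x,r))}{r^k}-\theta\bigg|\,\frac{dr}{r}\,d\cH^k_0(x)\le CR^k.
\end{equation}
\end{The}

A central step in \cite{Pre} is that a Euclidean uniform measure whose tangent at infinity is flat must itself be flat. The two theorems above come from a counterexample to this rigidity.

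\begin{The}[A uniform measure that is flat only at infinity]\label{t:uniform}
The normed spaces of Theorem~\ref{t:main} can be chosen to contain a closed analytic $k$-dimensional submanifold $\Sigma$, with infinitely many connected components, such that
\[
\cS^k_0(\Sigma\cap\B(x,r))=r^k\qquad\text{for all $x\in\Sigma$ and $r>0$},
\]
and such that $\cS^k_0\res(R^{-1}\Sigma)$ converges weakly, as $R\to+\infty$, to $\cS^k_0\res V$ for a $k$-dimensional subspace $V$.
\end{The}

The submanifold is explicit:
\begin{equation}\label{eq:Sigma}
\Sigma=\R^m\times(\Z^2\times S)^p\times\{0,1\}^q\subset\R^m\times(\R^3\times\R^3)^p\times\R^q,
\end{equation}
where $S\subset\R^3$ is a small round sphere and $k=m+2p$. The difficulty lies in finding the norm.

Integration along $\R^m$ replaces the indicator of the unit ball by the volume of its parallel sections, and this function can be prescribed rather freely. We choose it to be positive definite and not twice differentiable at the origin. Seen from one of its points, the lattice $\Z^2$ then has more mass than the plane at every scale. This surplus exceeds the loss caused by spreading each lattice point over a small sphere, and the density ratio of $\Z^2\times S$ turns out to be monotone in the radius (Section~\ref{sect:lattice}). Two-point spaces have density ratios with the opposite monotonicity, and a suitable product of all these ratios is exactly constant (Section~\ref{sect:compensation}). In Section~\ref{sect:norm} we realize this product by a strictly convex $C^1$ norm.

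The norm is invariant under rotations of each copy of $\R^3$ and under exchange of the two copies in each pair. Thus the tangent spaces of $\Sigma$ are images of its tangent at infinity under linear isometries. We may therefore discretize the spheres by much finer lattices, replace the new points by spheres, and continue indefinitely. The limit is the set $E$ (Sections~\ref{sect:discrete} and~\ref{sect:proof}).

Some ingredients have a history in this subject. The local uniformity of the 2-sphere, which is Archimedes' theorem, appears in the work of Kowalski and Preiss \cite{KP}, and Nimer built Euclidean uniform measures from finite unions of 2-spheres \cite{Nim}. A product of two-point spaces occurs among the 1-uniform metric spaces classified by Bate \cite{Bat}. Our positive definite function is a modification of one of Wendland \cite{Wen}.

The example also settles the converse of the area formula for horizontal submanifolds \cite[Theorem~1.3]{Mag} in the negative, for groups of any step.

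\begin{Cor}\label{c:groups}
Let $k\ge k_0$ and let $\G$ be a homogeneous group with a horizontal subgroup $V$ of dimension at least $k+n_0$. Then there are a homogeneous distance on $\G$ and a compact set $E\subset V$ such that $\cS^k_0\res E$ is a finite nonzero measure, satisfies \eqref{eq:density} and vanishes on every $C^1$ submanifold of degree $k$.
\end{Cor}

Our norms are not of class $C^2$, and we make no attempt to estimate $k_0$ and $n_0$. The construction says nothing about polytope norms, nor about sets of density exactly one \cite{JM}. It would be interesting to know the least dimension $k$ in which the density theorem can fail.

\section{Basic notions}\label{sect:notions}

\subsection{Distances and measures}

We use the terminology of \cite{Mag} for homogeneous groups $\G=H^1\oplus\cdots\oplus H^\iota$. If $\iota=1$, the homogeneous distances are those induced by norms, and only this case is needed before the proof of Corollary~\ref{c:groups}. Closed balls are denoted by $\B(x,r)$. The measures $\cH^k_0$ and $\cS^k_0$ arise from Carath\'eodory's construction with gauge $(\operatorname{diam}/2)^k$, using arbitrary sets and closed balls, respectively. We write $|\cdot|$ for Euclidean norms, $B_E(x,r)$ for closed Euclidean balls, $\cH^k_{|\cdot|}$ for the Euclidean surface measure and $\omega_m$ for the volume of the Euclidean unit ball of $\R^m$.

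For a $k$-dimensional $C^1$ submanifold $\Sigma$ of a normed space, the area formula \cite[Theorems~1.2 and~1.3]{Mag} reads
\begin{equation}\label{eq:area}
\cH^k_{|\cdot|}\res\Sigma=\beta_d(T_x\Sigma)\,\cS^k_0\res\Sigma,\qquad
\beta_d(V)=\cH^k_{|\cdot|}(V\cap\B(0,1)).
\end{equation}

A compactly supported measure $\mu$ is {\em Ahlfors $k$-regular} if $cr^k\le\mu(\B(x,r))\le Cr^k$ for $x\in\spt\mu$ and $0<r\le1$. It is then comparable with the restrictions of $\cH^k_0$ and $\cS^k_0$ to its support, which is called an Ahlfors $k$-regular set. A set is {\em purely $k$-unrectifiable} if it meets every Lipschitz image of $\R^k$ in an $\cH^k_0$ null set. If a compact set $E\subset\R^n$ with $\cH^k_0(E)<+\infty$ is not purely $k$-unrectifiable, then by \cite[Theorems~6.2 and~15.19]{Mat95} there are $x\in E$ and a $k$-dimensional subspace $V$ such that, for every $\delta>0$,
\begin{equation}\label{eq:tangent}
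\cH^k_0\big(\{y\in E\cap B_E(x,r):\dist(y-x,V)>\delta r\}\big)=o(r^k)\quad\text{as }r\to0^+ .
\end{equation}

\subsection{Profiles and sums of normed spaces}

For functions of a variable $t>0$ we set $D=t\,\frac{d}{dt}$. A function has a {\em zero of order $j$} at $T$ if, on some interval $[T-\delta,T]$, it is the product of $(T-t)^j$ and a smooth positive function. A norm is {\em round} if it is strictly convex and of class $C^1$ away from the origin.

\begin{Def}[Profile]
A {\em profile} is a $C^1$ function $f:[0,+\infty)\to[0,1]$, of class $C^2$ on $(0,+\infty)$, such that $f(0)=1$, $f'(0)=0$ and $\{f>0\}$ is a bounded interval $[0,T_f)$. We also require constants $c_f,C>0$ such that on $(0,T_f)$, with $b=-\log f$,
\begin{equation}\label{eq:profile}
b'>0,\qquad b''\ge c_f\,(b')^2,\qquad |D^2f|+\frac{(Df)^2}{f}\le Cf^{1/2}.
\end{equation}
\end{Def}

The last inequality holds near $T_f$ if $f$ has a zero of order at least four there. Positive integer powers and dilates of profiles are profiles.

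\begin{Lem}\label{l:sum}
Let $X$ and $Y$ be finite dimensional spaces with round norms, let $f$ be a profile and let $k>1/c_f$. Then
\begin{equation}\label{eq:sum}
\big\{(x,y)\in X\times Y:\ \|y\|\le T_f,\ \|x\|\le f(\|y\|)^{1/k}\big\}
\end{equation}
is the unit ball of a round norm.
\end{Lem}

\begin{proof}
By \eqref{eq:profile}, the function $f^{c_f}$ is concave and strictly decreasing on $[0,T_f]$. Its power $h=f^{1/k}$ has exponent less than one. Hence $h$ is strictly concave and $h'(t)\to-\infty$ as $t\to T_f$, while $h'(0)=0$. It follows that $\{(s,t):|t|\le T_f,\ |s|\le h(|t|)\}$ is the unit ball of a round norm $\rho$ on $\R^2$. This norm is strictly increasing in $|s|$ and in $|t|$, and \eqref{eq:sum} is the unit ball of the norm $\rho(\|x\|,\|y\|)$.

Since $\partial_s\rho(0,t)=\partial_t\rho(s,0)=0$ for $s,t\ne0$, the latter norm is differentiable away from the origin, hence $C^1$ by convexity. If two points and their midpoint have norm one, the properties of $\rho$ show that $\|x\|$ takes the same value at the three points, and so does $\|y\|$. By the strict convexity of $X$ and $Y$, the points coincide.
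\end{proof}

\subsection{Regular functions}

Density ratios will be written as functions of $t=1/r$, and the following norm controls them at large radii. Set $\mathrm w(t)=\min\{t,1\}^{7/2}$. For $H$ continuous on $[0,+\infty)$ and $C^2$ on $(0,+\infty)$, let
\[
[H]=\sup|H|+\sup_{t>0}\frac{|DH(t)|+|D^2H(t)|}{\mathrm w(t)} .
\]
We call $H$ {\em regular} if it is constant for large $t$ and both $DH/\mathrm w$ and $D^2H/\mathrm w$ have finite limits at $0$. Products and compositions with smooth functions preserve regularity and are continuous with respect to $[\,\cdot\,]$. If $H$ is regular, the three functions $(H-H(0))/\mathrm w$, $DH/\mathrm w$ and $D^2H/\mathrm w$ are bounded and uniformly continuous in the variable $\log t$.

\section{Lattices of spheres}\label{sect:lattice}

This section proves the monotonicity of the density ratio of $\Z^2\times S$. We fix
\[
\phi(s)=e^{-s^{3/2}}(1-s)_+^5(1+5s),\qquad I=\int_{\R^2}\phi(|z|)\,dz .
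\]
The function $\phi$ is a profile. Indeed $(1-s)^5(1+5s)$ has derivative $-30s(1-s)^4$. Moreover, the three summands $s^{3/2}$, $-5\log(1-s)$ and $-\log(1+5s)$ of $-\log\phi$ satisfy $b''\ge c(b')^2$ on $(0,1)$ with $c=1/3$, $1/5$ and $1$, so the Cauchy--Schwarz inequality allows $c_\phi=1/9$.

\begin{Lem}\label{l:lattice}
The function $L(t)=t^2\sum_{\xi\in\Z^2}\phi(t|\xi|)$ satisfies $L'>0$ on $(0,+\infty)$. Furthermore, there is $c_0>0$ such that
\begin{equation}\label{eq:L}
D^i\big(L(t)-I-c_0t^{7/2}\big)=O(t^4)\qquad\text{for $0<t\le1$ and $i=0,1,2$}.
\end{equation}
\end{Lem}

\begin{proof}
Write $F_j(|\xi|)=\int_{\R^j}\phi(|x|)e^{-2\pi i x\cdot\xi}dx$. The function $(1-|x|)_+^5(1+5|x|)$ is positive definite on $\R^5$ by \cite{Wen}, hence also on $\R^4$, where it has a nonnegative Fourier transform. By Bernstein's theorem $e^{-|x|^{3/2}}$ is an average of Gaussians, so its Fourier transform is everywhere positive. Convolving the two transforms, we get $F_4>0$. The standard recursion for radial Fourier transforms then gives
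\begin{equation}\label{eq:F}
F_2'(\rho)=-2\pi\rho F_4(\rho)<0\qquad\text{for }\rho>0 .
\end{equation}

Let $\chi\in C_c^\infty(\R^2)$ be radial and equal to one near the origin, and set $\Phi(x)=\phi(|x|)+\chi(x)|x|^{3/2}$. Near the origin
\[
\Phi(x)=1-15|x|^2+|x|^3\Phi_0(|x|^{1/2})
\]
with $\Phi_0$ analytic. For $i\le2$, the function $(x\cdot\nabla)^i\Phi$ therefore has bounded derivatives up to order three near the origin, and its fourth derivatives are $O(|x|^{-1})$. Elsewhere it is smooth, except across the unit circle, where it is $C^2$ and piecewise smooth. Its distributional derivatives of order four are thus finite measures, and its Fourier transform is $O(\rho^{-4})$. Since $x\cdot\nabla$ corresponds to $-2-D$ on radial transforms, we obtain $D^i\widehat\Phi=O(\rho^{-4})$ for $i\le2$.

Away from the origin, the Fourier transform of $|x|^{3/2}$ equals $-c_1\rho^{-7/2}$, where $c_1=-\pi^{-5/2}\Gamma(7/4)/\Gamma(-3/4)>0$. The transform of $(1-\chi)|x|^{3/2}$ decays rapidly at infinity, along with its derivatives. Hence
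\[
D^i\big(F_2(\rho)-c_1\rho^{-7/2}\big)=O(\rho^{-4})\qquad\text{for $\rho\ge1$ and $i\le2$}.
\]
These bounds justify the Poisson summation formula
\[
L(t)=I+\sum_{\xi\in\Z^2\setminus\{0\}}F_2(|\xi|/t)
\]
and two termwise differentiations. They give \eqref{eq:L} with $c_0=c_1\sum_{\xi\ne0}|\xi|^{-7/2}$, while \eqref{eq:F} gives $L'>0$.
\end{proof}

For an integer $\kappa\ge3$, let $S\subset\R^3$ be the sphere centered at the origin with area $2^{-\kappa}$. Its diameter $a$ satisfies $\pi a^2=2^{-\kappa}$, and we set $T=1/a>2$. By Archimedes' theorem,
\begin{equation}\label{eq:archimedes}
\cH^2_{|\cdot|}(S\cap B_E(w,s))=\pi s^2\qquad\text{for $w\in S$ and $0\le s\le a$}.
\end{equation}
We regard $\Z^2$ as a subset of $\R^3$ and equip $\R^3\times\R^3$ with the round norm and the measure
\[
N(u,w)=(|u|^4+|w|^4)^{1/4},\qquad\nu_S=\cH^2_{|\cdot|}\res(\Z^2\times S).
\]
Let $U\subset\R^2$ be the disc of radius $a$ centered at the origin. By \eqref{eq:archimedes}, the density ratio
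\begin{equation}\label{eq:G}
G(t)=\frac{t^2}{I}\int\phi\big(tN(y-x)\big)\,d\nu_S(y)
=\frac{t^2}{I}\sum_{\xi\in\Z^2}\int_U\phi\big(tN(\xi,z)\big)\,dz
\end{equation}
does not depend on $x\in\Z^2\times S$.

\begin{Pro}\label{p:G}
If $\kappa$ is sufficiently large, then $G$ is regular and has the following properties.
\begin{enumerate}
\item $G(0)=2^{-\kappa}$, $G'>0$ on $(0,T)$ and $G=1$ on $[T,+\infty)$.
\item $1-G$ has a zero of order six at $T$.
\item Near $0$ we have $G'\ge ct^{5/2}$ and $G''\ge ct^{3/2}$, with $c>0$.
\end{enumerate}
\end{Pro}

\begin{proof}
The sum in \eqref{eq:G} is locally finite, so $G$ is $C^2$ on $(0,+\infty)$. For $t\ge1$ only $\xi=0$ contributes and
\[
G(t)=\frac{2\pi}{I}\int_0^{at}\phi(s)\,s\,ds .
\]
This proves all the claims concerning $[1,+\infty)$.

For $t\le1$ we write $G=2^{-\kappa}I^{-1}(L-R)$, where
\[
R(t)=2^\kappa t^2\sum_{\xi\in\Z^2}\int_U\big(\phi(t|\xi|)-\phi(tN(\xi,z))\big)\,dz .
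\]
For $i\le2$ we have $|(D^i\phi)'(s)|\le Cs^{1/2}$ on $(0,+\infty)$. Therefore $D^i$ of the last integrand is bounded in absolute value by
\[
Ct^{3/2}\big(N(\xi,z)^{3/2}-|\xi|^{3/2}\big)\le Ct^{3/2}a^{3/2}(1+|\xi|)^{-5/2},
\]
and its quotient by $t^{3/2}$ has a limit as $t\to0$. Summing over $\xi$, we find that $t^{-7/2}D^iR$ has a limit at $0$ and that
\[
|D^iR(t)|\le Ca^{3/2}t^{7/2},
\]
with $C$ independent of $\kappa$. By Lemma~\ref{l:lattice} we have $tL'\ge ct^{7/2}$ on $(0,1]$ and $t^2L''\ge ct^{7/2}$ near $0$. The remaining claims follow when $a$ is small.
\end{proof}

From now on $\kappa$ is fixed according to this proposition.

\section{Compensation by two-point spaces}\label{sect:compensation}

The set $\{0,1\}$, weighted by a profile $f$, has density ratio $1+f(t)$, which decreases from $2$ to $1$. Here we cancel a product of functions like $G$ by a product of such ratios.

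We first set aside a profile $f_0$, whose support is larger than that of all the later ones. It will absorb the errors arising in Section~\ref{sect:norm}.

\begin{Lem}\label{l:f0}
There are $\vartheta\in(0,1)$, $T'<T$ and a regular profile $f_0$, with $T_{f_0}=T_0:=T/\vartheta$, such that
\[
G(\vartheta t)\,(1+f_0(t))=1\qquad\text{for }t\ge T'.
\]
In addition, $b_0=-\log f_0$ satisfies $b_0''>0$ on $(0,T_0)$ and is a positive multiple of $t^{7/2}$ near $0$.
\end{Lem}

\begin{proof}
To the left of $T$, the function $b=-\log(1/G-1)$ is the sum of $-6\log(T-t)$ and a smooth function. We may therefore fix $t_*<T$ such that $b'>0$ and $b''\ge(b')^2/7$ on $[t_*,T)$, and $0<b(t_*)<t_*b'(t_*)$.

We redefine $b$ on $[0,t_*]$ by requiring $b(0)=b'(0)=0$ and prescribing $b''$. We take $b''$ continuous and positive on $(0,t_*]$, proportional to $t^{3/2}$ near $0$, with the given value at $t_*$, with integral $b'(t_*)$ and with barycenter $t_*-b(t_*)/b'(t_*)$. This is possible because the barycenter lies in $(0,t_*)$, and the resulting function $b$ is $C^2$ on $[0,T)$. It suffices to choose $\vartheta\in(t_*/T,1)$, $T'=t_*/\vartheta$ and $f_0(t)=e^{-b(\vartheta t)}$ for $t<T_0$, extended by zero.
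\end{proof}

\begin{Pro}\label{p:product}
There are an integer $p\ge2$ and regular profiles $f_1,\ldots,f_{q-1}$, where $q=p\kappa$, such that $T_{f_l}=T$ for $l\ge1$ and
\begin{equation}\label{eq:product}
G(t)^{p-1}\,G(\vartheta t)\prod_{l=0}^{q-1}\big(1+f_l(t)\big)=1\qquad\text{for all }t\ge0 .
\end{equation}
\end{Pro}

\begin{proof}
Consider the regular functions
\[
g=-\log G,\qquad \tilde g(t)=-\log\big(G(\vartheta t)(1+f_0(t))\big),\qquad\gamma=(p-1)g+\tilde g .
\]
We have $\gamma(0)=(q-1)\log2$ and $\gamma=0$ on $[T,+\infty)$. Since $g$ has a zero of order six at $T$, the quotient $gg''/(g')^2$ tends to $5/6$ there. By Proposition~\ref{p:G} we can fix $\delta>0$, independent of $p$, such that
\begin{align*}
&g'\le-ct^{5/2},\quad g''\le-ct^{3/2}&&\text{on }(0,\delta],\\
&\tilde g=0,\quad gg''\le\tfrac67(g')^2&&\text{on }[T-\delta,T).
\end{align*}
For large $p$ we then have $\gamma'<0$ and $\gamma''<0$ on $(0,\delta]$, whereas $\gamma'\le-cp$ and $|\gamma''|\le Cp$ on $[\delta,T-\delta]$. Consequently, for large $p$, at each point of $(0,T)$ we have $\gamma'<0$ and at least one of the conditions
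\begin{equation}\label{eq:cases}
\text{(a)}\quad\gamma''\le\tfrac13(\gamma')^2,\qquad\qquad
\text{(b)}\quad\gamma\le3\ \text{ and }\ \gamma\gamma''\le\tfrac67(\gamma')^2 .
\end{equation}

Set $M=2^{q-1}$. The polynomial
\[
P(s)=\sum_{i=0}^{M-1}s^i=\prod_{l=1}^{q-1}\big(1+s^{2^{l-1}}\big)
\]
is a diffeomorphism of $[0,1]$ onto $[1,M]$. We define $f=P^{-1}(e^\gamma)$ and $f_l=f^{2^{l-1}}$, so that \eqref{eq:product} holds. The function $f$ is regular, $f(0)=1$, $f'<0$ on $(0,T)$, and $f$ has a zero of order six at $T$. To see that it is a profile, it remains to bound $b''/(b')^2$ from below, where $b=-\log f$.

Let $\mathsf e$ and $\mathsf v$ be the mean and the variance of the probability distribution $f^i/P(f)$ on $\{0,\ldots,M-1\}$. Differentiating $\gamma=\log\sum_ie^{-ib}$, we get $\gamma'=-\mathsf e\,b'$ and $\gamma''=\mathsf v\,(b')^2-\mathsf e\,b''$, that is
\begin{equation}\label{eq:bsecond}
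\frac{b''}{(b')^2}=\frac{\mathsf v}{\mathsf e}-\mathsf e\,\frac{\gamma''}{(\gamma')^2}.
\end{equation}
Our distribution is nonincreasing, hence it is a convex combination of uniform distributions on sets $\{0,\ldots,j\}$. Such a uniform distribution has mean $s=j/2$ and second moment $(4s^2+s)/3$. Jensen's inequality yields $\mathsf v\ge(\mathsf e^2+\mathsf e)/3$. In case (a), the right-hand side of \eqref{eq:bsecond} is thus at least $1/3$.

In case (b) we have $P(f)\le e^3<21$. Since $M\ge32$, this forces $f\le\bar f$ for an absolute constant $\bar f<1$. As $p\to\infty$, uniformly for $0<f\le\bar f$,
\[
\mathsf e=(1+o(1))\frac{f}{1-f},\qquad
\mathsf v=(1+o(1))\frac{f}{(1-f)^2},\qquad
\gamma=(1+o(1))\log\frac1{1-f}.
\]
Using $\log\frac1{1-f}\ge f$, we conclude for large $p$ that
\[
\frac{b''}{(b')^2}\ge\frac{\mathsf v}{\mathsf e}-\frac{6\,\mathsf e}{7\gamma}\ge\frac{1/7-o(1)}{1-f}\ge\frac18 . \qedhere
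\]
\end{proof}

From now on $p$, $q$ and the profiles $f_0,\ldots,f_{q-1}$ are fixed.

\section{Construction of the norm and of the uniform measure}\label{sect:norm}

We start from the Euclidean space $\R^m$ and attach the factors of \eqref{eq:Sigma} one at a time, through Lemma~\ref{l:sum}. For large $m$ the density ratios are almost multiplicative under this operation, and a small change of $f_0$ restores the exact identity.

\subsection{Attaching a factor}

A {\em factor} is a triple $(Y,\nu,f)$ of one of two kinds, with associated data $j$, $I_f$ and $G_f$.
\begin{enumerate}
\item A {\em spherical factor} has $Y=(\R^3\times\R^3,N)$, $\nu=\nu_S$ and $f(s)=\phi(\tau s)$, with $\tau\in\{1,\vartheta\}$. We set $j=2$, $I_f=I/\tau^2$ and $G_f(t)=G(\tau t)$.
\item A {\em two-point factor} has $Y=\R$, $\nu=\delta_0+\delta_1$ and any profile $f$. We set $j=0$, $I_f=1$ and $G_f=1+f$.
\end{enumerate}
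In both cases the distribution of $\|y-x\|$ under $\nu$ is the same for all $x\in\spt\nu$, and $\nu(\B(x,r))\le Cr^j$. We define the linear operator
\[
\cT_kH(t)=\frac{t^j}{I_f}\int f(t\|y-x\|)\,H\big(t\,f(t\|y-x\|)^{-1/k}\big)\,d\nu(y),
\]
where the integrand is zero when $f$ vanishes. Notice that $\cT_k1=G_f$.

We say that a measure $\sigma$ on a normed space $X$ has {\em density ratio $H$ in dimension $k$} if, for a constant $c>0$,
\[
\sigma(\B(x,r))=c\,r^kH(1/r)\qquad\text{for all $x\in\spt\sigma$ and $r>0$}.
\]
Suppose this holds with $H$ bounded, and give $X\times Y$ the unit ball \eqref{eq:sum}. By Fubini's theorem, $\sigma\otimes\nu$ has density ratio $\cT_kH$ in dimension $k+j$.

\begin{Lem}\label{l:convergence}
Fix a factor with $G_f$ regular. If $H$ is regular and $[H_k-H]\to0$ as $k\to\infty$, then $[\cT_kH_k-G_fH]\to0$. Moreover, $\cT_kH_k(0)=G_f(0)H_k(0)$ for large $k$.
\end{Lem}

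\begin{proof}
By linearity we may assume that $H$ and $H_k$ vanish at $0$. Fix $s\ge0$, abbreviate $f(ts)$ by $f$, and set $\lambda=f^{-1/k}\ge1$ and $J_k(t)=f\,H(t\lambda)$. Where $f>0$ we have
\[
D\big(H(t\lambda)\big)=(DH)(t\lambda)\Big(1-\frac{Df}{kf}\Big),\qquad
|(D^lH)(t\lambda)|\le[H]\,\lambda^{7/2}\,\mathrm w(t)
\]
for $l\le2$. By \eqref{eq:profile}, the quantities $f$, $|Df|$, $|D^2f|$ and $(Df)^2/f$ are at most $Cf^{1/2}$. For $k\ge14$ we also have $f^{1/2}\lambda^{7/2}\le f^{1/4}$. Hence, for $i\le2$,
\begin{equation}\label{eq:J}
D^iJ_k=\sum_{l=0}^i\binom il(D^{i-l}f)\,(D^lH)(t\lambda)+O\big(k^{-1}[H]\,f^{1/4}\,\mathrm w(t)\big),
\end{equation}
and $|D^iJ_k|\le C[H]f^{1/4}\mathrm w(t)$. In particular $J_k$, extended by zero, is $C^2$.

The set where $f(t\|y-x\|)>0$ has $\nu$ measure at most $Ct^{-j}$. Differentiating under the integral, we get $|D^i\cT_kH|\le C[H]\,\mathrm w$ for $i\le2$, with $C$ independent of $k$. Regularity has not been used so far, so this bound also applies to $H_k-H$. It remains to prove that $[\cT_kH-G_fH]\to0$.

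Since $H$ is regular,
\[
|(D^lH)(t\lambda)-D^lH(t)|\le\lambda^{7/2}\,\varpi(\lambda)\,\mathrm w(t),
\]
where $\varpi$ is bounded and tends to zero as $\lambda\to1$. The product $f^{1/4}\varpi(f^{-1/k})$ tends to zero uniformly for $0<f\le1$. By \eqref{eq:J}, the quotient $D^i(J_k-fH)/\mathrm w$ tends to zero uniformly in $s$ and $t$, and integration concludes the proof.
\end{proof}

\subsection{The last factor}

The next lemma finds the profile that replaces $f_0$.

\begin{Lem}\label{l:last}
Let $H_\infty=1/(1+f_0)$. Suppose that $[H_k-H_\infty]\to0$, that $H_k(0)=1/2$ and that $H_k=H_\infty$ on $[T,+\infty)$. Then for every large $k$ there is a profile $f$, with $T_f=T_0$ and $c_f>1/k$, such that
\begin{equation}\label{eq:last}
H_k(t)+f(t)\,H_k\big(tf(t)^{-1/k}\big)=1\qquad\text{for }0<t<T_0 .
\end{equation}
\end{Lem}

\begin{proof}
For large $k$ we have $1/3\le H_k<1$ on $[0,T_0)$. We set $\Lambda=\log H_k$ and $B=-\log(1-H_k)$, and observe that $[\Lambda]$ is bounded independently of $k$. With $f=e^{-b}$, equation \eqref{eq:last} becomes
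\[
b=B(t)+\Lambda(\tau),\qquad\tau=te^{b/k}.
\]
The derivative of the right-hand side with respect to $b$ is $O(1/k)$. So there is a unique solution $b(t)$, of class $C^2$ on $(0,T_0)$, and $b(t)\to B(0)+\Lambda(0)=0$ as $t\to0$. Differentiation gives
\begin{equation}\label{eq:Db}
\begin{split}
Db&=DB+(D\Lambda)(\tau)\,(1+Db/k),\\
D^2b&=D^2B+(D^2\Lambda)(\tau)\,(1+Db/k)^2+(D\Lambda)(\tau)\,D^2b/k .
\end{split}
\end{equation}

On $[T,T_0)$ we have $1-H_k(t)=1-G(\vartheta t)$, which has a zero of order six at $T_0$. Writing $s=T_0-t$, we obtain $b=-6\log s+O(1)$ and
\[
Db=\frac{6T_0}{s}\big(1+O(s+1/k)\big),\qquad
D^2b=\frac{6T_0^2}{s^2}\big(1+O(s+1/k)\big).
\]
Hence there is $T_1<T_0$ such that $b'>0$ and $b''\ge(b')^2/7$ on $[T_1,T_0)$ for all large $k$. The same estimates show that $f$, extended by zero, is $C^2$ across $T_0$ and satisfies the last inequality of \eqref{eq:profile} near $T_0$.

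On $(0,T_1]$ the function $b$ is bounded independently of $k$, so $\tau/t\to1$ uniformly. Notice that $b_0=-\log(1-H_\infty)+\log H_\infty$. From \eqref{eq:Db}, the convergence of $H_k$ and the regularity of $H_\infty$, it follows that
\[
\sup_{0<t\le T_1}t^{-7/2}\,|D^ib-D^ib_0|\to0\qquad\text{for }i=1,2 .
\]
By Lemma~\ref{l:f0}, the functions $b'$ and $b''$ are then positive and comparable on $(0,T_1]$ with $t^{5/2}$ and $t^{3/2}$, uniformly for large $k$. Thus $f$ is a profile, with $c_f$ independent of $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:uniform}]
The measure $\cL^m$ on the Euclidean space $\R^m$ has density ratio $1$ in dimension $m$. For large $m$ we attach, in this order,
\begin{enumerate}
\item $p-1$ spherical factors with profile $\phi$,
\item the two-point factors with profiles $f_1,\ldots,f_{q-1}$,
\item one spherical factor with profile $\phi(\vartheta\,\cdot)$.
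\end{enumerate}
The resulting measure has a density ratio $H_k$ in dimension $k=m+2p$. Applying Lemma~\ref{l:convergence} at each step and using \eqref{eq:product}, we get $[H_k-H_\infty]\to0$ as $m\to\infty$ and $H_k(0)=1/2$.

The value $\cT_kH(t)$ only depends on the restriction of $H$ to $[t,+\infty)$, and the factors in (1) and (2) have $G_f=1$ on $[T,+\infty)$. Hence $H_k(t)=G(\vartheta t)=H_\infty(t)$ for $t\ge T$. We finally attach the two-point factor provided by Lemma~\ref{l:last}, which makes the density ratio identically one.

By Lemma~\ref{l:sum} we have obtained a round norm on a space of dimension $k+4p+q$. Up to a permutation of the coordinates, our measure is $\sigma=\cH^k_{|\cdot|}\res\Sigma$, with $\Sigma$ as in \eqref{eq:Sigma}, and for some $c_*>0$
\begin{equation}\label{eq:uniform}
\sigma(\B(x,r))=c_*r^k\qquad\text{for all $x\in\Sigma$ and $r>0$}.
\end{equation}
Letting $r\to0$ gives $\beta_d(T_x\Sigma)=c_*$, so $\sigma=c_*\cS^k_0\res\Sigma$ by \eqref{eq:area}.

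The set $S^p\times\{0,1\}^q$ is bounded and has area $2^{-p\kappa}2^q=1$. By the convergence of Riemann sums, $\cH^k_{|\cdot|}\res(R^{-1}\Sigma)$ tends weakly to $\cH^k_{|\cdot|}\res V$, where $V$ is spanned by $\R^m$ and the $p$ lattices. Letting $r\to+\infty$ in \eqref{eq:uniform} gives $\beta_d(V)=c_*$, and \eqref{eq:area} yields the claimed convergence.

The construction works for every large $m$, hence for every large $k$, with $n_0=4p+q$. Larger ambient dimensions are reached by an $\ell^2$ sum with a Euclidean space.
\end{proof}

\subsection{Sections of the unit ball}

We fix a large $m\ge2p$ and write the space just constructed as $\R^m\times Y$. Here
\[
Y=(\R^3)^p\times(\R^3)^p\times\R^q
\]
has coordinates $y=(u,w,z)$, and $|y|_\infty$ denotes the largest of the numbers $|u_i|$, $|w_i|$ and $|z_l|$.

\begin{Pro}\label{p:psi}
Each nonempty section $\{v\in\R^m:(v,y)\in\B(0,1)\}$ is a Euclidean ball centered at the origin. Write the volume of the section over $y$ as $\omega_m\psi(y)$. Then $\psi:Y\to[0,1]$ is Lipschitz, depends only on the numbers $N(u_i,w_i)$ and $|z_l|$, and vanishes for $|y|_\infty\ge T_0$.
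\end{Pro}

\begin{proof}
We argue by induction on the factors. Attaching a factor with variable $y'$ in dimension $k'\in[m,2m]$ replaces $\psi(y)$ by $h^m\psi(y/h)$, where $h=f(\|y'\|)^{1/k'}$, and by zero where $h=0$. Since $T_f\le T_0$, only the Lipschitz property needs a check. The new function is continuous, and where $h>0$ its gradient is bounded almost everywhere by $C+Cf^{m/k'-1}|f'|$. This is bounded, because $m/k'\ge1/2$ and $|f'|\le Cf^{3/4}$ by \eqref{eq:profile}.
\end{proof}

For any Radon measure $\mu$ on $Y$, Fubini's theorem gives
\begin{equation}\label{eq:lift}
(\cL^m\otimes\mu)\big(\B((v,x),r)\big)=\omega_mr^m\int\psi\Big(\frac{y-x}{r}\Big)\,d\mu(y).
\end{equation}

\section{Discretization of the sphere}\label{sect:discrete}

We approximate $S$ by finite sets that look like square lattices around most of their points. In the sequel, constants may depend on all the objects fixed so far.

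\begin{Lem}\label{l:discrete}
For every small $\eta>0$ there are $\ep\in[\eta^3/2,2\eta^3]$ and finite sets $A^\circ\subset A\subset S$ with the following properties, where the constants do not depend on $\eta$.
\begin{enumerate}
\item $\ep^2\#A=2^{-\kappa}$ and $\#(A\setminus A^\circ)\le C\eta\,\#A$. Distinct points of $A$ have distance at least $\ep/2$.
\item If $\alpha\in A$ and $\ep/3\le s\le1$, then $c(s/\ep)^2\le\#(A\cap B_E(\alpha,s))\le C(s/\ep)^2$.
\item Let $s\ge\ep$. If $\chi:S^p\to[0,1]$ has Lipschitz constant at most $C_1/s$ and support of diameter at most $C_1s$, then
\[
\bigg|\ep^{2p}\sum_{A^p}\chi-\int_{S^p}\chi\,d\cH^{2p}_{|\cdot|}\bigg|\le C\Big(\eta^2+\frac\ep s\Big)\min\{s,1\}^{2p},
\]
where $C$ also depends on $C_1$.
\item If $\alpha\in A^\circ$, then there is a bijection $\xi\mapsto\alpha_\xi$ from a subset of $\Z^2$ containing $\{\xi\in\Z^2:|\xi|\le\eta^2/\ep\}$ onto $A\cap B_E(\alpha,3\eta^2)$, such that $|\alpha_\xi-\alpha|=(1+O(\eta^2))\,\ep|\xi|$.
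\end{enumerate}
\end{Lem}

\begin{proof}
Consider the closed Voronoi cells in $S$ of a maximal $\eta$-separated subset of $S$. Each cell lies within distance $\eta$ of its center. Let $Z$ be the set of points belonging to at least two cells, and let $Z_\rho$ be its closed $\rho$-neighborhood in $S$. A spherical cap that misses $Z$ lies in one cell. In any ball of radius $2\eta$, the set $Z$ is covered by a bounded number of great circles. Covering larger caps by balls of radius $\eta$, we get
\begin{equation}\label{eq:Z}
\cH^2_{|\cdot|}(Z_\rho\cap B_E(\alpha,s))\le C\rho\, s\,(1+s/\eta)\qquad\text{for $\alpha\in S$, $\rho\le\eta$, $s>0$}.
\end{equation}

On the cap of radius $2\eta$ around the center of a cell, the orthogonal projection to the tangent plane at that center is a bijection onto a disc. It is 1-Lipschitz and its inverse is $(1+C\eta^2)$-Lipschitz. We fix a square lattice of mesh $\eta^3$ in each of these planes. Let $A$ consist of the points of $S\setminus Z_{2\eta^3}$ that project to the lattice of their own cell, and let $A^\circ=A\setminus Z_{4\eta^2}$. Distinct points of $A$ have distance at least $\eta^3$.

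For $\alpha\in A$, let $Q_\alpha$ be the preimage in the cap of the half-open lattice square of side $\eta^3$ centered at the projection of $\alpha$. Then $Q_\alpha\subset B_E(\alpha,\eta^3)$, so $Q_\alpha$ lies in the cell of $\alpha$ and misses $Z$. The sets $Q_\alpha$ are pairwise disjoint, have area $(1+O(\eta^2))\eta^6$ and cover $S\setminus Z_{3\eta^3}$. We define $\ep$ by $\ep^2\#A=2^{-\kappa}$, and \eqref{eq:Z} gives $\ep=(1+O(\eta^2))\eta^3$.

If $\alpha\in A\setminus A^\circ$, then $Q_\alpha$ is contained in $Z_{5\eta^2}$, whose area is $O(\eta)$. This proves (1).

The upper bound in (2) follows from the disjointness of the sets $Q_\alpha$. By \eqref{eq:Z}, the part of $S\cap B_E(\alpha,s)$ they leave uncovered has area at most $C(\eta^2+\ep/s)\min\{s,1\}^2$. Together with \eqref{eq:archimedes}, this gives the lower bound when $s/\ep$ exceeds a fixed constant. For smaller $s$ it suffices to count $\alpha$ itself.

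To prove (3), consider the products of $p$ sets $Q_\alpha$. They have diameter $O(\ep)$ and measure $(1+O(\eta^2))\ep^{2p}$, and $\chi$ oscillates by $O(\ep/s)$ on each of them. Those meeting $\spt\chi$ have total measure at most $C\min\{s,1\}^{2p}$. The uncovered part of $\spt\chi$ has measure at most $C(\eta^2+\ep/s)\min\{s,1\}^{2p}$. Adding these errors gives (3).

Finally, if $\alpha\in A^\circ$, the cap $S\cap B_E(\alpha,3\eta^2)$ lies in one cell and misses $Z_{2\eta^3}$. There $A$ is the full preimage of a lattice, which proves (4).
\end{proof}

\section{Proof of the main theorems}\label{sect:proof}

\subsection{The Cantor set}

Fix a small $\eta_0>0$. For $j\ge0$, let $\ep_j$, $A_j$ and $A_j^\circ$ be given by Lemma~\ref{l:discrete} with $\eta=\eta_j=2^{-j}\eta_0$. We define scales and sets of digits by
\[
\ell_0=1,\qquad\ell_{j+1}=\ep_j\ell_j,\qquad\cD_j=A_j^p\times\{0,1\}^q .
\]
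Since $q=p\kappa$, we have $\#\cD_j=\ep_j^{-2p}$. The digits are placed alternately in the variables $u$ and $w$: for $d=(\alpha,\zeta)\in\cD_j$ we set $\iota_j(d)=(\alpha,0,\zeta)\in Y$ if $j$ is even and $\iota_j(d)=(0,\alpha,\zeta)$ if $j$ is odd.

Let $K\subset Y$ be the compact set of all sums
\[
x=\sum_{j\ge0}\ell_j\,\iota_j(d_j),\qquad d_j=(\alpha_j,\zeta_j)\in\cD_j,
\]
and let $\mu$ be the law of $x$ when the digits are independent and uniformly distributed. A {\em $j$-cylinder} is the subset of $K$ obtained by fixing $d_0,\ldots,d_j$. Its diameter with respect to $|\cdot|_\infty$ is at most $2\ell_{j+1}$.

If the digits of $x$ and $x'$ first differ at the index $j$, then
\begin{equation}\label{eq:separation}
\tfrac14\ell_{j+1}\le\tfrac12\ell_j|d_j-d_j'|_\infty\le|x-x'|_\infty\le5\ell_j|d_j-d_j'|_\infty .
\end{equation}
The first and the last inequality follow from $|d_j-d_j'|_\infty\ge\ep_j/2$. If $\zeta_j\ne\zeta_j'$, then $|d_j-d_j'|_\infty=1$ and the middle inequality is clear. Otherwise it holds because the sphere components of index $j+1$ lie in the other variable, so the relevant tail is at most $2\ell_{j+2}\le\ell_{j+1}/4$. In particular, the digits of a point are unique and each $j$-cylinder has measure $\ell_{j+1}^{2p}$.

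The measure $\mu$ is Ahlfors $2p$-regular. To see this, consider the $|\cdot|_\infty$-ball of radius $r$ around $x\in K$. If $\ell_{j+1}/4\le r<\ell_j/4$, its points $x'\in K$ share the digits $d_0,\ldots,d_{j-1}$ and satisfy $|d_j'-d_j|_\infty\le2r/\ell_j$. If $2\ell_{j+1}\le r<2\ell_j$, it contains all the points that share these digits and satisfy $|d_j'-d_j|_\infty\le r/(5\ell_j)$. Lemma~\ref{l:discrete}(2) gives the upper bound in the first case and the lower bound in the second.

\subsection{The density estimate}

For $x\in K$ and $r>0$ we set
\[
\Delta(x,r)=\bigg|\frac{\omega_m}{r^{2p}}\int\psi\Big(\frac{y-x}{r}\Big)\,d\mu(y)-c_*\bigg| .
\]
This is a bounded function. We also introduce the intermediate scales and the exceptional sets
\[
r_j=\eta_j^2\ell_j/T_0\in(\ell_{j+1},\ell_j),\qquad\cB_j=\{x\in K:\alpha_j\notin(A_j^\circ)^p\}.
\]
By Lemma~\ref{l:discrete}(1) we have $\mu(\cB_j)\le C2^{-j}$.

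\begin{Pro}\label{p:estimate}
Let $j\ge1$, $x\in K$ and $\ell_{j+1}\le r\le r_{j-1}$. If either $r<\ell_j/(2T_0)$ or $x\notin\cB_{j-1}$, then
\[
\Delta(x,r)\le C\big(\eta_j^2+\ell_{j+1}/r\big).
\]
\end{Pro}

\begin{proof}
We compare $\mu$ near $x$ with the uniform measure of Section~\ref{sect:norm}, rescaled by $\ell_j$. Since $\psi$ is invariant under the exchange of $u$ and $w$, we may assume that $j$ is odd. Set $s=r/\ell_j\ge\ep_j$.

We first remove from $y-x$ the terms of index greater than $j$. This changes $y-x$ by at most $2\ell_{j+1}\le2r$. Both the old and the new integrand vanish unless $|y-x|_\infty\le(T_0+2)r$. As $\psi$ is Lipschitz, the integral changes by $O(r^{2p}\ell_{j+1}/r)$.

We have $(T_0+2)r<\ell_{j-1}/4$. By \eqref{eq:separation}, the points $y$ involved share with $x$ the digits $d_0,\ldots,d_{j-2}$ and the component $\zeta_{j-1}$. With $\Xi=\ep_{j-1}^{-1}(A_{j-1}^p-\alpha_{j-1})$, the new integral is therefore
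\begin{equation}\label{eq:truncated}
\ell_j^{2p}\sum_{u\in\Xi}\ \sum_{\zeta\in\{0,1\}^q}\ep_j^{2p}\sum_{w\in A_j^p}
\psi\Big(\frac{(u,\,w-\alpha_j,\,\zeta-\zeta_j)}{s}\Big).
\end{equation}

Next we replace $A_j$ by $S$. Define
\[
W(u)=\sum_{\zeta\in\{0,1\}^q}\int_{S^p}\psi\Big(\frac{(u,\,w-\alpha_j,\,\zeta-\zeta_j)}{s}\Big)\,d\cH^{2p}_{|\cdot|}(w).
\]
Only the points $u$ with $|u|_\infty<T_0s$ contribute to \eqref{eq:truncated} or have $W(u)\ne0$. By Lemma~\ref{l:discrete}(2), at most $C\max\{s,1\}^{2p}$ of them belong to $\Xi$. Lemma~\ref{l:discrete}(3) shows that \eqref{eq:truncated} equals
\begin{equation}\label{eq:W}
\ell_j^{2p}\sum_{u\in\Xi}W(u)+O\big((\eta_j^2+\ell_{j+1}/r)\,r^{2p}\big).
\end{equation}
On the other hand, \eqref{eq:uniform} and \eqref{eq:lift} give the exact identity
\begin{equation}\label{eq:model}
\omega_m\sum_{\xi\in(\Z^2)^p}W(\xi)=c_*s^{2p}.
\end{equation}

It remains to replace $\Xi$ by the lattice. If $s<1/(2T_0)$, the sums in \eqref{eq:W} and \eqref{eq:model} both reduce to $W(0)$ and we are done. Otherwise $x\notin\cB_{j-1}$. Since $T_0s\le\eta_{j-1}^2/\ep_{j-1}$, Lemma~\ref{l:discrete}(4), applied to each component of $\alpha_{j-1}$, pairs points $u\in\Xi$ with points $\xi\in(\Z^2)^p$ in such a way that every nonzero term of either sum occurs, and
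\[
|u_i|=(1+O(\eta_j^2))\,|\xi_i|\qquad\text{for }i=1,\ldots,p .
\]
The function $W$ depends only on $|u_1|,\ldots,|u_p|$ and is $C/s$-Lipschitz. Each pair containing a nonzero term has $|\xi|_\infty\le Cs$, hence $|W(u)-W(\xi)|\le C\eta_j^2$. There are at most $Cs^{2p}$ such pairs. The two sums thus differ by $O(\eta_j^2s^{2p})$, and the claim follows from \eqref{eq:W} and \eqref{eq:model}.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorems~\ref{t:main} and~\ref{t:carleson}]
We set
\[
E=[0,1]^m\times K,\qquad\lambda=(\cL^m\res[0,1]^m)\otimes\mu .
\]
The measure $\lambda$ is Ahlfors $k$-regular with support $E$, which proves (1). Consider the products of half-open dyadic cubes of a fixed size with $j$-cylinders. They are translates of each other and partition $E$ up to a null set. As the size and $j$ vary, they determine Borel measures on $[0,1)^m\times K$. By translation invariance, both $\cH^k_0\res E$ and $\cS^k_0\res E$ are constant multiples of $\lambda$.

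Suppose that $E$ is not purely $k$-unrectifiable, and take a point $(v,x)\in E$ and a subspace $V$ as in \eqref{eq:tangent}. Let $e$ be a coordinate vector of $\R^m$ or of $\R^q$. For every large $j$, one of the two points $(v,x)\pm\ell_je$ belongs to $E$. In the case of $\R^q$, it is obtained by changing one entry of $\zeta_j$. For each fixed $\delta>0$, the ball of radius $\delta\ell_j$ around this point has measure at least $c(\delta\ell_j)^k$. Then \eqref{eq:tangent} forces $e\in V$. It follows that
\[
\dim V\ge m+q=m+p\kappa>m+2p=k,
\]
a contradiction. This proves (2).

We now claim that, for $j\ge2$, $x\in K$ and $r_j\le r\le r_{j-1}$,
\begin{equation}\label{eq:final}
\Delta(x,r)\le C2^{-j}+C\,\mathbf 1_{\cB_{j-1}}(x)\min\{r/\ell_j,\ \ell_j/r\}.
\end{equation}
In this range $\ell_{j+1}/r\le C\eta_j$, so Proposition~\ref{p:estimate} gives the claim when $x\notin\cB_{j-1}$ or $r<\ell_j/(2T_0)$. If $r\ge\ell_j$, we apply the proposition with index $j-1$, which is allowed since $r\le r_{j-1}<\ell_{j-1}/(2T_0)$. For the remaining radii it suffices that $\Delta$ is bounded.

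By the Borel--Cantelli lemma, $\mu$-a.e.\ $x$ belongs to finitely many sets $\cB_j$. For these points \eqref{eq:final} gives $\Delta(x,r)\to0$ as $r\to0^+$. Let $\varrho(v)$ be the Euclidean distance of $v$ from the boundary of $[0,1]^m$. By \eqref{eq:lift},
\begin{equation}\label{eq:ratio}
\bigg|\frac{\lambda(\B((v,x),r))}{r^k}-c_*\bigg|=\Delta(x,r)\qquad\text{for $(v,x)\in E$ and $r\le\varrho(v)$}.
\end{equation}
This proves (3), with $\theta=c_*\cH^k_0(E)$.

To prove \eqref{eq:carleson}, fix $(v_0,x_0)\in E$ and $i\ge0$ with $\ell_{i+1}<R\le\ell_i$. Only the intervals $[r_j,r_{j-1}]$ with $j\ge i$ meet $(0,R]$, and $\log(r_{j-1}/r_j)\le Cj$. Integrating \eqref{eq:final}, and using the boundedness of $\Delta$ for $r\ge r_1$, we get
\[
\int_0^R\Delta(x,r)\,\frac{dr}{r}\le C+C\sum_{j>i}\mathbf 1_{\cB_j}(x).
\]
Let $K'$ be the union of the $i$-cylinders that meet $\{x:|x-x_0|_\infty\le T_0R\}$. We have $\mu(K')\le CR^{2p}$, and the independence of the digits gives $\mu(K'\cap\cB_j)\le C2^{-j}\mu(K')$ for $j>i$. Hence
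\[
\int_{K'}\int_0^R\Delta(x,r)\,\frac{dr}{r}\,d\mu(x)\le CR^{2p}.
\]
Since $E\cap\B((v_0,x_0),R)\subset B_E(v_0,R)\times K'$, this and \eqref{eq:ratio} bound the part of \eqref{eq:carleson} where $r\le\varrho(v)$. In the remaining part the difference of densities is bounded, so its contribution is at most
\[
CR^{2p}\int_{[0,1]^m\cap B_E(v_0,R)}\log_+\frac{R}{\varrho(v)}\,dv\le CR^k . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:groups}]
The group operation on $V\subset H^1$ is the vector sum. We identify $V$ with a normed space of Theorem~\ref{t:main} and extend its norm to $H^1$. Let $d_0$ be any homogeneous distance and let $P_1:\G\to H^1$ be the canonical projection, which is a homomorphism. Then
\[
d(x,y)=\max\{\|P_1y-P_1x\|,\ \delta\,d_0(x,y)\}
\]
is a homogeneous distance, and for small $\delta>0$ it agrees on $V$ with the distance of the norm. As before, translation invariance shows that $\cS^k_0\res E$ is a constant multiple of $\lambda$, hence it satisfies \eqref{eq:density}.

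A $C^1$ submanifold of degree $k$ has topological dimension at most $k$. Its intersection with $E$ is contained in its image under a linear projection onto $V$, and this image is covered by countably many Lipschitz images of $\R^k$. The intersection is therefore negligible.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} G.~Antonelli, A.~Merlo, {\em On rectifiable measures in Carnot groups: Marstrand--Mattila rectifiability criterion}, J. Funct. Anal. 283 (2022).

\bibitem{Bat} D.~Bate, {\em On 1-regular and 1-uniform metric measure spaces}, preprint, 2025.

\bibitem{Bes} A.~S.~Besicovitch, {\em On the fundamental geometrical properties of linearly measurable plane sets of points (II)}, Math. Ann. 115 (1938), 296--329.

\bibitem{CGLT} V.~Chousionis, J.~Garnett, T.~Le, X.~Tolsa, {\em Square functions and uniform rectifiability}, Trans. Amer. Math. Soc. 368 (2016), 6063--6102.

\bibitem{CMT} V.~Chousionis, V.~Magnani, J.~T.~Tyson, {\em On uniform measures in the Heisenberg group}, Adv. Math. 363 (2020).

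\bibitem{CT} V.~Chousionis, J.~T.~Tyson, {\em Marstrand's density theorem in the Heisenberg group}, Bull. Lond. Math. Soc. 47 (2015), 771--788.

\bibitem{DS} G.~David, S.~Semmes, {\em Analysis of and on uniformly rectifiable sets}, American Mathematical Society, 1993.

\bibitem{DeL} C.~De Lellis, {\em Rectifiable sets, densities and tangent measures}, European Mathematical Society, 2008.

\bibitem{DM} G.~Del Nin, A.~Merlo, {\em Marstrand's density theorem for arbitrary norms in the plane}, arXiv:2508.15400.

\bibitem{JM} A.~Julia, A.~Merlo, {\em On sets with unit Hausdorff density in homogeneous groups}, arXiv:2203.16471.

\bibitem{Kir} B.~Kirchheim, {\em Rectifiable metric spaces: local structure and regularity of the Hausdorff measure}, Proc. Amer. Math. Soc. 121 (1994), 113--123.

\bibitem{KP} O.~Kowalski, D.~Preiss, {\em Besicovitch-type properties of measures and submanifolds}, J. Reine Angew. Math. 379 (1987), 115--151.

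\bibitem{Lor03} A.~Lorent, {\em Rectifiability of measures with locally uniform cube density}, Proc. London Math. Soc. 86 (2003), 153--249.

\bibitem{Lor07} A.~Lorent, {\em A Marstrand theorem for measures with polytope density}, Math. Ann. 338 (2007), 451--474.

\bibitem{Mag} V.~Magnani, {\em Towards a theory of area in homogeneous groups}, Calc. Var. Partial Differential Equations 58 (2019). Theorem numbers refer to the arXiv version of October 2018.

\bibitem{Mar} J.~M.~Marstrand, {\em The $(\varphi,s)$ regular subsets of $n$-space}, Trans. Amer. Math. Soc. 113 (1964), 369--392.

\bibitem{Mat75} P.~Mattila, {\em Hausdorff $m$ regular and rectifiable sets in $n$-space}, Trans. Amer. Math. Soc. 205 (1975), 263--274.

\bibitem{Mat95} P.~Mattila, {\em Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

\bibitem{Mer22} A.~Merlo, {\em Geometry of 1-codimensional measures in Heisenberg groups}, Invent. Math. 227 (2022), 27--148.

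\bibitem{Mer23} A.~Merlo, {\em Marstrand--Mattila rectifiability criterion for 1-codimensional measures in Carnot groups}, Anal. PDE 16 (2023).

\bibitem{MMP} A.~Merlo, M.~Mourgoglou, C.~Puliatti, {\em On the density problem in the parabolic space}, arXiv:2211.04222.

\bibitem{Nim} A.~D.~Nimer, {\em Conical 3-uniform measures: a family of new examples and characterizations}, J. Differential Geom. 121 (2022).

\bibitem{Pig} A.~Pigati, {\em Gaussian rigidity and width of measures}, arXiv:2610.20385.

\bibitem{Pre} D.~Preiss, {\em Geometry of measures in $\R^n$: distribution, rectifiability, and densities}, Ann. of Math. 125 (1987), 537--643.

\bibitem{Tol} X.~Tolsa, {\em Uniform measures and uniform rectifiability}, J. Lond. Math. Soc. 92 (2015), 1--18.

\bibitem{Wen} H.~Wendland, {\em Piecewise polynomial, positive definite and compactly supported radial functions of minimal degree}, Adv. Comput. Math. 4 (1995), 389--396.

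\end{thebibliography}

\end{document}
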